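\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\bi}{\mathbf{i}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\slt}{\mathfrak{sl}_2}
\newcommand{\HY}{\mathrm{HY}}
\newcommand{\HH}{\mathrm{HH}}
\newcommand{\HHH}{\mathrm{HHH}}
\newcommand{\BPS}{\mathrm{BPS}}
\newcommand{\Kos}{\mathrm{Kos}}
\newcommand{\FT}{\mathrm{FT}}
\newcommand{\can}{\mathrm{can}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\lk}{\mathrm{lk}}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\Exp}{Exp}
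\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\sgn}{sgn}

\title{BPS homology of links}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We categorify the Labastida--Mari\~no--Ooguri--Vafa (LMOV) invariants of an arbitrary framed link. To each cable we attach a finite-dimensional graded vector space with commuting actions of $\slt$ and of the group permuting the parallel copies. Up to a canonical spectral sequence, the $y$-ified Khovanov--Rozansky homology of the cables is the symmetric algebra on these spaces tensored with $\CC[x,y]$. Consequently the triply graded Poincar\'e series of the cables satisfy LMOV integrality, and the refined BPS numbers are symmetric in $q$ and $t$. The main tool is a canonical splitting map from the homology of any link to the tensor product of the homologies of complementary sublinks.
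\end{abstract}

\maketitle

\section{Introduction}

The colored HOMFLY-PT invariants of a link are rational functions with many poles. Labastida, Mari\~no, Ooguri and Vafa \cite{OV,LMV} predicted that almost all of these poles cancel in the plethystic logarithm of the generating function, and that the remaining integers count BPS states. Gukov, Schwarz and Vafa \cite{GSV} proposed that link homology should see the spaces of these states. In this paper we lift the LMOV structure to link homology, for all links and all colors.

Oblomkov and Rozansky \cite{OR} attach to a link $L$ with set of components $I$ a module over $R(L)=\CC[x_i,y_i]_{i\in I}$, together with a Fourier symmetry exchanging $x$ and $y$. They conjecture that it is the $y$-ified homology $\HY(L)$ of Gorsky and Hogancamp \cite{GH}. We work with $\HY(L)$. It is graded by monomials in $a,q,t$, with $\deg x_i=q$ and $\deg y_i=t$. We write $\ch$ for the graded dimension with the signs of \S\ref{sec:not}. These signs are determined by the monomials, so $\ch\HY(L)$ is equivalent to the full Poincar\'e series.

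Let $L$ have components $K_1,\dots,K_\ell$ with framings $f_1,\dots,f_\ell$. For $\bn\in\ZZ_{\ge0}^\ell$ let $L^\bn$ be the link with $n_\kappa$ parallel copies of $K_\kappa$. We construct an action of $S_\bn=\prod_\kappa S_{n_\kappa}$ on $\HY(L^\bn)$ and put
\[
Z_L=\sum_{\mu}\ch\Hom_{S_\bn}\bigl(V_\mu,\HY(L^\bn)\bigr)\,s_\mu(X).
\]
Here $\mu=(\mu^1,\dots,\mu^\ell)$ runs over tuples of partitions, $n_\kappa=|\mu^\kappa|$, $V_\mu$ is the irreducible representation, and $s_\mu(X)=\prod_\kappa s_{\mu^\kappa}(X_\kappa)$.

\begin{theorem}\label{thm:main}
For every framed oriented link $L$,
\[
\Log Z_L=\frac{1}{(1-q)(1-t)}\sum_{\mu\neq\emptyset}N_\mu(a,q,t)\,s_\mu(X),
\]
where $N_\mu\in\ZZ[a^{\pm1},q^{\pm1},t^{\pm1},(qt)^{1/2}]$ and $N_\mu(a,q,t)=N_\mu(a,t,q)$.
\end{theorem}

For a knot and $\mu=(1)$ this is the symmetry of the super-polynomial \cite{DGR,OR,GHM}. At $qt=1$ it is the framed LMOV conjecture. We deduce the theorem from statements about the homology groups themselves, which we now outline.

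\subsection{The splitting maps}

We regard $\HY(L)$ as a coherent sheaf on $(\CC^2)^I$, the space of configurations of one point per component. Fix an order on $I$. For a set partition $\pi$ of $I$ put
\[
M_\pi=\bigotimes_{J\in\pi}\HY(L_J),
\]
where $L_J$ is the sublink formed by the components in $J$. We write $\pi\ge\pi'$ if $\pi'$ refines $\pi$, and $\hat1$ for the partition with one block.

\begin{theorem}\label{thm:split}
For every oriented link there are degree-preserving $R(L)$-linear maps $\varphi_{\pi,\pi'}\colon M_\pi\to M_{\pi'}$, $\pi\ge\pi'$, with the following properties.
\begin{enumerate}
\item $\varphi_{\pi',\pi''}\varphi_{\pi,\pi'}=\varphi_{\pi,\pi''}$, and $\varphi_{\pi,\pi'}$ is the tensor product of the corresponding maps for the blocks of $\pi$.
\item $\varphi_{\pi,\pi'}$ is an isomorphism near any point $z\in(\CC^2)^I$ such that $z_i\neq z_j$ whenever $i,j$ lie in one block of $\pi$ and in different blocks of $\pi'$.
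\item The maps commute with the isomorphisms induced by Markov moves.
\end{enumerate}
\end{theorem}

Crossing changes alone do not give such maps, because for crossings of opposite signs the natural maps go in opposite directions. We first define $\varphi$ away from the diagonals and then extend it by Hartogs' principle. This is possible because the diagonals have codimension two, so both $x$ and $y$ are needed.

\subsection{BPS homology}

The maps $\varphi$ make $J\mapsto\HY(L_J)$ a cocommutative coalgebra. We define $\BPS(L)$ as its space of derived primitive elements, with the center of mass removed (\S\ref{sec:inv}). The derived functor contributes a fourth grading $p$.

\begin{theorem}\label{thm:bps}
Let $L$ be a nonempty oriented link.
\begin{enumerate}
\item $\BPS(L)$ is a finite-dimensional link invariant. It carries an action of $\slt$ whose Weyl group exchanges $q$ and $t$.
\item There is a spectral sequence
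\[
E_1=\bigoplus_\pi\ \bigotimes_{J\in\pi}\bigl(\BPS(L_J)\otimes\CC[x,y]\bigr)\ \Longrightarrow\ \HY(L).
\]
\item If $L$ is framed, then $S_\bn$ acts on $\BPS(L^\bn)$ and commutes with $\slt$. This representation is an invariant of the framed link, and
$N_\mu=\ch\Hom_{S_\bn}(V_\mu,\BPS(L^\bn))$.
\end{enumerate}
\end{theorem}

\subsection{The LMOV invariants}

Put $z=q^{1/2}-q^{-1/2}$. We use the framed HOMFLY-PT skein theory in which $\sigma-\sigma^{-1}=z$, a positive kink equals $a^{1/2}$, and a circle equals $(a^{1/2}-a^{-1/2})/z$. Let $W_\lambda(L)$ be $a^{-\sum f_\kappa|\lambda^\kappa|/2}$ times the value of the cable of $L$ with minimal Hecke idempotents of shapes $\lambda^\kappa$ inserted. Our convention is that $\sigma$ acts by $q^{1/2}$ on the one-row idempotent. Square brackets denote plethystic substitution.

\begin{theorem}\label{thm:lmov}
For every framed oriented link $L$,
\begin{multline*}
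\Log\sum_\lambda(-1)^{\sum f_\kappa|\lambda^\kappa|}\,W_\lambda(L)\,s_\lambda(X)\\
=-\frac1{z^2}\sum_{\mu\ne\emptyset}N_\mu(a,q,q^{-1})\prod_\kappa s_{\mu^\kappa}\bigl[(-1)^{f_\kappa}a^{-1/2}(q^{1/2}-q^{-1/2})X_\kappa\bigr],
\end{multline*}
and $N_\mu(a,q,q^{-1})\in\ZZ[a^{\pm1},z^2]$.
\end{theorem}

Up to signs, transposition of partitions and a power of $a$, the coefficients of $N_\mu(a,q,q^{-1})$ are the LMOV integers. So $\BPS(L^\bn)$ categorifies them.

\subsection{Earlier work}

The LMOV conjecture was proved by Liu and Peng \cite{LP}. Its framed version, which goes back to \cite{MV}, was recently proved by Liu, Peng and Zhu \cite{LPZ}. These results concern Euler characteristics. Kameyama and Nawata \cite{KN} conjectured a refinement for the refined Chern--Simons invariants of torus knots, and Mellit \cite{Me} proved integrality theorems of this shape for series built from Macdonald polynomials. We know of no earlier construction for the homology of general links.

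Crossing-change maps and their invertibility at generic $y$ are due to Gorsky and Hogancamp \cite{GH}, following Batson and Seed \cite{BS}. Symmetric group actions on cables appear in \cite{GLW,GW,GHW}. The principle that the logarithm of a factorizable family lives on the diagonal is used in \cite{KS,Ok,Me} and underlies chiral Koszul duality \cite{FG}. The $\slt$-action on $\HY$ is a theorem of Gorsky, Hogancamp and Mellit \cite{GHM}. We use it for the symmetry statements, but not for finiteness or integrality.

\section{Labeled braids}

\subsection{Notations}\label{sec:not}

We work over $\CC$ and put $R=\CC[x_1,\dots,x_m]$. Our three gradings are the Hochschild degree $k$, the internal degree $g$ and the homological degree $h$. The variables $x$ have $(k,g,h)=(0,2,0)$, and the variables $y$ have $(0,-2,2)$. The weight of the degree $(k,g,h)$ is
\[
a^k\,q^{(g+h)/2-k}\,t^{h/2}.
\]
In $\ch$ this weight is counted with the sign $(-1)^{k+h}$, and exchanging two tensor factors produces the sign $(-1)^{kk'+hh'}$. The fourth degree $p$, when present, contributes a further Koszul sign and a factor $(-1)^p$. The Adams operations defining $\Exp$ and $\Log$ raise $a^{1/2},q^{1/2},t^{1/2}$ to powers. Thus $\Exp$ computes characters of symmetric algebras.

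A \emph{labeled braid word} is a braid word whose strands are labeled by elements of a finite set $I$. A labeling $\bi=(i_1,\dots,i_m)$ of the endpoints gives a potential $\omega_\bi=\sum_c y_{i_c}x_c$. A \emph{curved complex} from $\bi$ to $\bi'$ is a graded $R$-bimodule over $\CC[y_i]_{i\in I}$ with an endomorphism $D$ of degree $(0,0,1)$ such that $D^2=\omega_\bi(x)-\omega_{\bi'}(x')$. Primes denote the right action. An \emph{equivalence} is a homotopy equivalence of degree zero.

\subsection{Rouquier complexes}\label{sec:rouq}

To describe a crossing, number its two positions $1,2$, let $s$ be their transposition, and let $i,j$ be their labels on the left. Put $\alpha=x_1-x_2$ and $\eta=y_i-y_j$. Let $B_s=R\otimes_{R^s}R$, with $1\otimes1$ in degree $g=-1$. Let $b\colon B_s\to R$ be multiplication and let $b^*\colon R\to B_s$ send $1$ to $x_1-x_2'$. The positive and negative crossings are
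\[
X^+=\bigl(B_s\oplus R,\ D=b+\eta b^*\bigr),\qquad X^-=\bigl(R\oplus B_s,\ D=b^*+\eta b\bigr).
\]
Here $B_s$ has $h=0$, and the generator of $R$ has $(g,h)=(\mp1,\pm1)$ in $X^\pm$. The complex $C(\beta)$ of a word is the tensor product of the complexes of its crossings.

Each edge of the diagram has a variable acting on $C(\beta)$. A \emph{passage} $v$ is a crossing together with one of its two strands, and $i(v)$ is the label of that strand. Let $\xi$ be $b^*$ on $X^+$ and $b$ on $X^-$. Put $\xi_v=\xi$ for the strand starting in position $1$, and $\xi_v=-\xi$ for the other strand. The $\xi_v$ anticommute and square to zero, and
\begin{equation}\label{eq:xi}
D=D|_{y=0}+\sum_v y_{i(v)}\xi_v,\qquad [D,\xi_v]=x_{v^-}-x_{v^+},
\end{equation}
where $v^-$ and $v^+$ are the edges before and after the passage.

A word is \emph{closed} if its two ends have the same labeling and $I$ is the set of components of its closure $L$. In that case termwise Hochschild homology $\HH(C(\beta))$ is an honest complex. Suppose that component $i$ has $m_i$ strands and self-writhe $e_i$, and put $\nu_i=(e_i+m_i-1)/2\in\ZZ$. We define
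\[
\HY(\beta)=H\bigl(\HH(C(\beta))\bigr)\otimes\bigotimes_{i\in I}\mathcal L_i ,
\]
where $\mathcal L_i$ is a line of degree $(-\nu_i,-e_i,-\nu_i)$. This space lies in even degrees $g$. By \eqref{eq:xi}, all edge variables of component $i$ induce the same operator $x_i$. So $\HY(\beta)$ is a finitely generated $R(L)$-module. Setting $y=0$ in the complex gives the Khovanov--Rozansky homology $\HHH(\beta)$.

We use two results of \cite{GH}.
\begin{itemize}
\item Words representing the same labeled braid have equivalent complexes. In particular $C(\beta)$ is invertible.
\item Let $\Tr$ be Hochschild homology in the last variable only, applied termwise with values in the derived category of bimodules. For a crossing of the last two strands with equal labels, $\Tr X^+$ and $\Tr X^-$ are equivalent to the identity bimodule shifted by $(1,1,1)$ and $(0,-1,0)$ respectively.
\end{itemize}
The second result gives the stabilization isomorphisms, which are natural in the complex being stabilized. With our normalization they preserve degrees, and $\HY(L)=\HY(\beta)$ is a link invariant.

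\subsection{Localization}

Let $\tau$ be a partition of $I$. Let $R^\tau_\bi$ be the ring obtained from $R[y]$ by inverting $x_c-x_d$ whenever $i_c$ and $i_d$ lie in different blocks. For each crossing we define a curved complex $G^\tau$ and a closed map $\rho^\tau\colon X^\pm\to G^\tau$.

If both labels lie in one block, then $G^\tau=R^\tau_\bi\otimes X^\pm$, and $\rho^\tau$ is the localization map. Otherwise $G^\tau$ is $R^\tau_\bi$ with right action twisted by $s$ and with $D=0$. In this case $\rho^\tau$ vanishes on $R$, and on $B_s$ it is
\begin{equation}\label{eq:rho}
u\otimes u'\mapsto \alpha^{-1}u\,s(u')\ \text{ for }X^+,\qquad u\otimes u'\mapsto u\,s(u')\ \text{ for }X^-.
\end{equation}
These maps kill the image of $b^*$, so they are closed. Taking tensor products we get $\rho^\tau\colon C(\beta)\to G^\tau(\beta)$. Let $\beta_J$ be the word formed by the strands with labels in $J$. After renaming variables, $G^\tau(\beta)$ is the localization of the external product $\boxtimes_{J\in\tau}C(\beta_J)$.

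\begin{lemma}\label{lem:loc}
The map $\rho^\tau$ induces a homotopy equivalence $R^\tau_\bi\otimes C(\beta)\to G^\tau(\beta)$.
\end{lemma}

\begin{proof}
Consider one crossing between different blocks. Once $\alpha$ is inverted, $B_s$ is the direct sum of the identity bimodule and the $s$-twisted bimodule. The first summand and the other term of $X^\pm$ form a contractible direct summand. For a crossing within a block there is nothing to prove. In both cases the right action on $G^\tau$ extends to the localized ring of the right labeling. Hence we can proceed through the word from left to right.
\end{proof}

Put $\Delta_\tau=\prod(x_i-x_j)$, the product over $i<j$ in different blocks. For a closed word, the K\"unneth formula gives a map
\[
\rho^\tau\colon\HY(\beta)\to M_\tau[\Delta_\tau^{-1}],
\]
which becomes an isomorphism after inverting $\Delta_\tau$. By construction these maps are transitive under refinement of $\tau$.

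We write $\rho^\infty$ for the variant in which all differences $x_c-x_d$ are inverted and \eqref{eq:rho} is used at every crossing. Its target is the localization of the bimodule $R_w[y]$, where $R_w$ is $R$ twisted by the permutation $w$ of $\beta$.

\subsection{Canonical equivalences}

The following is a curved form of Rouquier's canonicity \cite{Ro}.

\begin{lemma}\label{lem:can}
Let $\beta$ and $\beta'$ be words representing the same labeled braid.
\begin{enumerate}
\item Homotopy classes of maps $C(\beta)\to C(\beta')$ of degree zero form a line.
\item This line contains a unique equivalence $\can$ with $\rho^\infty\can\simeq\rho^\infty$. These equivalences are closed under composition and tensor product.
\item We have $\rho^\tau\can\simeq(\boxtimes_J\can_J)\rho^\tau$, where $\can_J$ is the canonical equivalence for the words $\beta_J,\beta'_J$.
\end{enumerate}
\end{lemma}

\begin{proof}
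Since $C(\beta)$ is invertible, its endomorphisms up to homotopy form the ring $R[y]$. The degree zero part of this ring is $\CC$, which gives (1). In the same way, by Lemma~\ref{lem:loc}, maps $C(\beta)\to G^\tau(\beta')$ form a free $R^\tau_\bi$-module of rank one. So they inject into the full localization.

If $e$ is an equivalence, then $\rho^\infty e\simeq u\rho^\infty$ for some $u$ of degree zero. This $u$ does not involve $y$. At $y=0$ the map $\rho^\infty$ identifies the homology of $X^\pm$, and hence that of any word, with the non-localized bimodule $R_w$. Therefore $u$ is a nonzero constant, and (2) follows. The two sides of (3) agree in the full localization, so they agree.
\end{proof}

\subsection{Traces}\label{sec:tr}

For bimodules that are flat on both sides there is a natural rotation isomorphism $\HH(M\otimes N)\cong\HH(N\otimes M)$, which we apply termwise. Let $X$ be a finite curved complex whose terms are finitely generated and projective on each side, and let $X^\vee$ be its dual. A closed map $u\colon M\otimes X\to X\otimes N$ has a trace \cite{PS}
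\[
\tr_X(u)\colon\HH(M)\to\HH(MXX^\vee)\xrightarrow{\,u\,}\HH(XNX^\vee)\cong\HH(NX^\vee X)\to\HH(N).
\]
On homology it depends only on the homotopy class of $u$. It is multiplicative in $X$, and it does not change if $X$ is replaced by an equivalent complex.

Evaluation and coevaluation are block diagonal for any decomposition of the underlying bimodule of $X$. So $\tr_X(u)$ is the sum of the traces of the diagonal blocks of $u$. We use this in the following form.

\begin{lemma}\label{lem:cyc}
Let $X$ consist of $r$ copies of $Y=Y_0\oplus Y_1$ placed on disjoint sets of strands. Suppose that $u$ is a composite of $r$ triangular maps, each taking one copy of $Y$ to the next in a cyclic order. Then $\tr_X(u)$ is the sum of the traces on $Y_0^{\boxtimes r}$ and $Y_1^{\boxtimes r}$. A homological shift of $Y_\epsilon$ by one changes the sign of its contribution.
\end{lemma}

\begin{proof}
The summands of $X$ are indexed by $\epsilon\in\{0,1\}^r$. By triangularity, a diagonal block vanishes unless $\epsilon$ dominates its cyclic shift. This forces $\epsilon$ to be constant. The supertrace of an $r$-cycle on the $r$-th tensor power of an odd line is $-1$.
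\end{proof}

Now let $\beta,\beta'$ be closed words with $\beta\gamma=\gamma\beta'$ as labeled braids. Put
\[
\ad_\gamma=\tr_{C(\gamma)}(\can)\colon\HY(\beta)\to\HY(\beta').
\]
The dual of $C(\gamma)$ is $C(\gamma^{-1})$. So $\ad_\gamma$ is the composite
\[
\HY(\beta)\cong\HY(\gamma\beta'\gamma^{-1})\cong\HY(\beta'\gamma^{-1}\gamma)\cong\HY(\beta')
\]
of canonical equivalences and a rotation. It is $R(L)$-linear, depends only on the braid $\gamma$, and satisfies $\ad_{\gamma\gamma'}=\ad_{\gamma'}\ad_\gamma$.

\begin{lemma}\label{lem:nat}
We have $\rho^\tau\ad_\gamma=(\bigotimes_J\ad_{\gamma_J})\rho^\tau$. Likewise, $\rho^\tau$ intertwines a stabilization isomorphism with the stabilization isomorphism of the relevant block.
\end{lemma}

\begin{proof}
Canonical equivalences commute with $\rho^\tau$ by Lemma~\ref{lem:can}. Rotation commutes with $\rho^\tau$ because it is natural and $\rho^\tau$ is multiplicative. Rotating a twisted bimodule only renames variables. This gives the first statement.

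For the second, apply naturality of stabilization to $C(\beta)\to G^\tau(\beta)$. Under the K\"unneth isomorphism, stabilization acts on the factor containing the last strand. The additional differences involving the new strand already act invertibly on homology, by \eqref{eq:xi}.
\end{proof}

\section{Splitting maps}

\subsection{Translations}\label{sec:trans}

Let $\partial_x$ be the derivation sending every edge variable to $1$, and let $\partial_y=\sum_i\partial/\partial y_i$. Both act on $C(\beta)$ and commute with $D$ and $\rho^\tau$. So they act on $\HY(L)$, and this action is locally nilpotent for degree reasons. Let $\bar x$ and $\bar y$ be the averages of the $x_i$ and of the $y_i$. The four operators $\bar x,\bar y,\partial_x,\partial_y$ generate a Weyl algebra, so
\begin{equation}\label{eq:trans}
\HY(L)=\HY^\circ(L)\otimes\CC[\bar x,\bar y],\qquad \HY^\circ(L)=\ker\partial_x\cap\ker\partial_y .
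\end{equation}
The elements $x_i-\bar x$ and $y_i-\bar y$ act on the first factor.

\begin{lemma}\label{lem:reg}
The element $\Delta_\tau$ is a nonzerodivisor on $M_\tau$. If $\tau=\{J,J'\}$ and $\Delta^y_\tau=\prod_{i\in J,\,j\in J'}(y_i-y_j)$, then $\Delta_\tau,\Delta_\tau^y$ is a regular sequence on $M_\tau$.
\end{lemma}

\begin{proof}
Apply \eqref{eq:trans} to each block. For $i\in J$ and $j\in J'$, the difference $x_i-x_j$ equals $\bar x_J-\bar x_{J'}$ plus an operator on the factors $\HY^\circ$. So it is a nonzerodivisor. For two blocks, $\pm\Delta_\tau$ is a monic polynomial in the free variable $\bar x_J-\bar x_{J'}$. Similarly, $\Delta^y_\tau$ is monic in the independent free variable $\bar y_J-\bar y_{J'}$.
\end{proof}

\subsection{Crossing changes}

There is a closed map of degree zero $\psi\colon X^+\to X^-$ which is the identity on $B_s$ and multiplication by $\eta$ on $R$. Cancelling the two copies of $B_s$ identifies its cone, up to a shift, with
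\[
\Kos=\bigl(R[y]\otimes\Lambda[\theta],\ D=\alpha\theta+\eta\,\partial_\theta\bigr).
\]
Both $\alpha$ and $\eta$ are null-homotopic on $\Kos$. So at a crossing between components $i\ne j$, the map induced by $\psi$ on $\HY$ is an isomorphism wherever $z_i\neq z_j$. If $i$ and $j$ lie in different blocks of $\tau$, then \eqref{eq:rho} gives
\begin{equation}\label{eq:rhopsi}
\rho^\tau\psi=\alpha\rho^\tau .
\end{equation}

\subsection{Extension across the diagonals}

Define
\begin{equation}\label{eq:phi}
\varphi_{\hat1,\tau}=\prod(x_i-x_j)^{\lk(i,j)}\cdot\rho^\tau\colon\HY(L)\to M_\tau[\Delta_\tau^{-1}],
\end{equation}
where the product is over $i<j$ in different blocks. Define $\varphi_{\pi,\pi'}$ as the tensor product of such maps over the blocks of $\pi$. The maps \eqref{eq:rho} change $g$ by $\mp1$, so $\varphi$ preserves degrees.

\begin{proof}[Proof of Theorem~\ref{thm:split}]
Properties (1) and (3) hold in the localizations, by transitivity of $\rho$ and Lemma~\ref{lem:nat}. By Lemma~\ref{lem:reg}, $M_\tau$ embeds in $M_\tau[\Delta_\tau^{-1}]$. So it remains to show, for $\tau=\{J,J'\}$, that $\varphi_{\hat1,\tau}$ takes values in $M_\tau$ and is an isomorphism on
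\[
U=\{z:\ z_i\neq z_j\text{ for all }i\in J,\ j\in J'\}.
\]

Let $\beta^+$ be obtained from $\beta$ by making all crossings between $J$ and $J'$ positive. Let $\beta^{\mathrm{sp}}$ be obtained by putting $J$ on top at all these crossings. Then $\beta^{\mathrm{sp}}$ is conjugate to $\beta_J\sqcup\beta_{J'}$ by a braid that shuffles $J$ over $J'$. By Lemma~\ref{lem:nat}, $\rho^\tau$ therefore identifies $\HY(\beta^{\mathrm{sp}})$ with $M_\tau$. Products of the maps $\psi$ give
\[
\HY(\beta)\xleftarrow{\ \psi_1\ }\HY(\beta^+)\xrightarrow{\ \psi_2\ }\HY(\beta^{\mathrm{sp}})=M_\tau ,
\]
and both arrows are isomorphisms on $U$.

For $i\in J$ and $j\in J'$, the number of crossings between $i$ and $j$ changed by $\psi_2$ exceeds the number changed by $\psi_1$ by $\lk(i,j)$. By \eqref{eq:rhopsi}, we get $\psi_2\psi_1^{-1}=\pm\varphi_{\hat1,\tau}$ where $\Delta_\tau\neq0$.

The set $U$ contains both $\{\Delta_\tau\ne0\}$ and $\{\Delta^y_\tau\ne0\}$. Hence the image of $\varphi_{\hat1,\tau}$ lies in
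\[
M_\tau[\Delta_\tau^{-1}]\cap M_\tau[(\Delta^y_\tau)^{-1}].
\]
This intersection equals $M_\tau$, because $\Delta_\tau,\Delta_\tau^y$ is a regular sequence. Since $M_\tau$ has no $\Delta_\tau$-torsion, $\varphi_{\hat1,\tau}$ agrees with the isomorphism $\pm\psi_2\psi_1^{-1}$ on all of $U$.
\end{proof}

\section{Symmetric group action}

\subsection{Cables}

We present a framed link by a braid $\beta$ together with an integer twisting number on each strand. The framing of a component is its self-writhe plus the sum of its twisting numbers. To form the cable, replace each strand of $K_\kappa$ by a \emph{bundle} of $n_\kappa$ parallel strands, and insert in it the prescribed power of the full twist $\FT$.

Let $I=\bigsqcup_\kappa I_\kappa$ be the set of components of the cable. An \emph{arrangement} $o$ specifies the order in which the labels of each $I_\kappa$ appear in the bundles. It determines a closed word $\beta_o$. Given braids $\gamma_\kappa$ on $n_\kappa$ strands, let $\Gamma$ be the braid with a copy of $\gamma_\kappa$ on every bundle of $K_\kappa$. Then $\beta_o\Gamma=\Gamma\beta_{o'}$, where $o'$ is the permuted arrangement.

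\begin{proposition}\label{prop:pure}
The map $\ad_\Gamma\colon\HY(\beta_o)\to\HY(\beta_{o'})$ depends only on $o$ and $o'$.
\end{proposition}

\begin{proof}
Let $\Gamma^\pm$ come from an elementary crossing $\sigma_c^{\pm1}$ on one component, and suppose this component has $r$ bundles. The pure braid group is normally generated by the elements $\sigma_c^2$. So it suffices to prove that $\ad_{\Gamma^+}=\ad_{\Gamma^-}$ for every $o$.

The canonical equivalence defining $\ad_{\Gamma^\pm}$ is a composite of $r$ canonical equivalences
\[
u^\pm\colon C\otimes X^\pm\to X^\pm\otimes C',
\]
each of which slides one crossing along one bundle. Here $C$ and $C'$ are complexes of the same word, with the labels of two adjacent strands of that bundle exchanged.

A closed map $X^+\to X^-$ of degree zero is a scalar on $B_s$ and a linear form in $y$ on $R$. Closedness forces it to be a multiple of $\psi$. Since $C$ is invertible, $\psi u^+$ and $u^-\psi$ lie in a one-dimensional space of homotopy classes. Both become multiplication by $\alpha$ under $\rho^\infty$, so they are homotopic. Thus $u^+$, $u^-$ and a homotopy define a triangular map
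\[
u\colon C\otimes\mathrm{Cone}(\psi)\to\mathrm{Cone}(\psi)\otimes C'.
\]
By Lemma~\ref{lem:cyc}, the trace of the composite of the $r$ maps $u$ is $\ad_{\Gamma^-}-\ad_{\Gamma^+}$.

We now compute the same trace with $\Kos$ in place of the cone. Let $\Xi$ be the sum of the $\xi_v$ along the first of the two strands minus the sum along the second. By \eqref{eq:xi}, the differentials of $C$ and $C'$ differ by $\eta\Xi$, and $[D,\Xi]$ is the difference of the values of $\alpha$ at the two ends. Also $\Xi^2=0$. Hence $1+\Xi\theta$ is a closed isomorphism $C\otimes\Kos\to\Kos\otimes C'$.

The endomorphisms of $\Kos$ up to homotopy form the ring $R[y]/(\alpha,\eta)$, whose degree zero part is $\CC$. So $u$ is homotopic to a scalar multiple of $1+\Xi\theta$. This map is triangular with equal diagonal entries, and the two summands of $\Kos$ have opposite parity. By Lemma~\ref{lem:cyc} the trace is zero.
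\end{proof}

Thus $\HY$ of a cable is a functor of the sets $I_\kappa$: a bijection acts by relabeling followed by $\ad_\Gamma$. We call this the \emph{untwisted} action. The same proof applies to $\HHH$.

Order $I$ so that each $I_\kappa$ is an interval. The action used in the introduction is the untwisted action multiplied by $\prod_\kappa\sgn(w_\kappa)^{f_\kappa}$, where $\sgn(w_\kappa)$ is the sign of a bijection $w_\kappa$ of ordered sets. We use the same rule for all subcables. A permutation $w\in S_\bn$ then gives maps $M_\pi\to M_{w\pi}$.

\begin{proposition}\label{prop:equiv}
These maps commute with the maps $\varphi$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:nat}, the untwisted action commutes with $\rho$. Two parallel copies of $K_\kappa$ have linking number $f_\kappa$. So $w$ changes the product in \eqref{eq:phi} by $(-1)^{f_\kappa}$ for each pair in $I_\kappa$ that it inverts and that lies in different blocks. This is the ratio of the twisting signs on the source and the target.
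\end{proof}

\subsection{Markov moves}

\begin{proposition}\label{prop:markov}
Up to isomorphism, the modules $\HY(L^\bn)$ with their symmetric group actions and the maps $\varphi$ depend only on the framed link $L$.
\end{proposition}

\begin{proof}
By Markov's theorem, two presentations are related by three kinds of moves: conjugation, moving a twist along a component, and stabilization with a compensating change of one twisting number. The first two moves conjugate the cable by a braid that intertwines the braids $\Gamma$. For them the claim follows from Lemma~\ref{lem:nat} and multiplicativity of $\ad$.

For a stabilization, let $T$ be the crossing, of sign $\pm$, of two bundles of $n$ strands. Removing the last $n$ strands one at a time by Markov moves gives an equivalence, up to the normalizing shift,
\[
\Tr^n C(T)\simeq C(\FT^{\pm1}).
\]
It is unique up to a scalar by Lemma~\ref{lem:can}. Let $\Phi$ be the induced isomorphism between the homologies of the two cables.

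By Lemma~\ref{lem:nat}, $\rho^\tau\Phi=(\bigotimes_J\Phi_J)\rho^\tau$, where each $\Phi_J$ comes from an equivalence of the same kind for a subcable. For the finest partition $\hat0$, the maps $\Phi_J$ are the ordinary stabilization isomorphisms. Since $\rho^{\hat0}\neq0$, this condition fixes the scalar in $\Phi$, and likewise in each $\Phi_J$. So these isomorphisms are canonical and commute with $\varphi$.

Finally, compute $\ad_\Gamma$ for the stabilized cable by first taking the trace over the copy of $\gamma_\kappa$ on the new bundle. This gives an equivalence
\[
\Tr^nC(T)\otimes C(\gamma_\kappa)\to C(\gamma_\kappa)\otimes\Tr^nC(T).
\]
By Lemma~\ref{lem:can}, it is a scalar multiple of the canonical equivalence for $\FT^{\pm1}$. Hence $\Phi\,\ad_\Gamma=c\,\ad_\Gamma\Phi$ for some $c\in\CC$. Applying $\rho^{\hat0}$ and Lemma~\ref{lem:nat} gives $c=1$.
\end{proof}

\section{Fourier symmetry}

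\subsection{The Lefschetz operator}

Choose a base edge $*_i$ on each component of a closed word, and order the passages of that component starting from $*_i$. On $\HH(C(\beta))$ put
\begin{equation}\label{eq:F}
F=\sum_{i\in I}\Bigl(2x_{*_i}\frac{\partial}{\partial y_i}+\sum_{\substack{v<v'\\ i(v)=i(v')=i}}\xi_v\xi_{v'}\Bigr).
\end{equation}
This operator has weight $q/t$. By \eqref{eq:xi},
\[
[D,F]=-\sum_v(x_{v^-}+x_{v^+})\xi_v,
\]
and the two passages of each crossing cancel in this sum. So $F$ acts on $\HY$. Moving $*_i$ past a passage $v$ changes $F$ by $-2[D,\xi_v\,\partial/\partial y_i]$. Hence the action does not depend on the base edges.

Formula \eqref{eq:F} is the operator $F_2$ of \cite{GHM}, with their expression for $u_2$ written out along the closed components. In our gradings their results read as follows.

\begin{theorem}[\cite{GHM}]\label{thm:ghm}
\leavevmode
\begin{enumerate}
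\item If two words represent the same braid, there is an equivalence between their complexes whose induced map on $\HY$ commutes with $F$.
\item For $r\ge0$, the operator $F^r$ maps the part of $\HY(L)$ of weight $a^kq^dt^{d+r}$ isomorphically onto the part of weight $a^kq^{d+r}t^d$. Hence $F$ extends to a locally finite action of $\slt$.
\end{enumerate}
\end{theorem}

\subsection{Compatibility}

\begin{proposition}\label{prop:sl2}
The maps $\ad_\gamma$ and $\varphi$ are $\slt$-equivariant.
\end{proposition}

\begin{proof}
A degree-preserving map that commutes with $F$ commutes with all of $\slt$. Canonical equivalences commute with $F$ by Theorem~\ref{thm:ghm}(1) and Lemma~\ref{lem:can}(1). A rotation preserves the operators $\xi_v$ and the edge variables, and only moves the base edges. This proves the claim for $\ad_\gamma$.

At a crossing between different blocks we have $\rho^\tau\xi_v=0$. At every other crossing, $\rho^\tau$ commutes with $\xi_v$. So $\rho^\tau$ intertwines \eqref{eq:F} with the sum of the operators $F$ of the blocks. Since $F$ commutes with the $x_i$, the same holds for $\varphi$.
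\end{proof}

\section{Link invariant}\label{sec:inv}

\subsection{The partition complex}

Let $\Pi$ be the lattice of partitions of $I$. By Theorem~\ref{thm:split}, $\pi\mapsto M_\pi$ is a diagram of $R(L)$-modules on $\Pi$, with arrows directed towards finer partitions. For a subposet $Q\subset\Pi$, the derived limit over $Q$ is computed by the cochain complex
\[
\mathcal C^p(Q)=\bigoplus_{\pi_0>\dots>\pi_p\text{ in }Q}M_{\pi_p}.
\]
Its differential is the alternating sum over deletions of one term of a chain, where $\varphi$ is applied when the last term is deleted. Put
\[
\cP(L)=\ker\bigl(\mathcal C(\Pi)\to\mathcal C(\Pi\setminus\{\hat1\})\bigr),\qquad
\BPS(L)=H(\cP(L))/(\bar x,\bar y).
\]
Thus $\cP(L)$ consists of the cochains supported on chains with $\pi_0=\hat1$. The cochain degree $p$ is the fourth grading.

\begin{proposition}\label{prop:supp}
The $R(L)$-module $H(\cP(L))$ is supported on the diagonal $\CC^2\subset(\CC^2)^I$.
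\end{proposition}

\begin{proof}
Let $z$ be a point off this diagonal. Choose $\tau=\{J,J'\}$ with $z_i\ne z_j$ for all $i\in J$ and $j\in J'$, and localize at $z$. By Theorem~\ref{thm:split}(2), every map $M_\pi\to M_{\pi\wedge\tau}$ becomes an isomorphism. So the diagram is pulled back from $\Pi_{\le\tau}$ along $\pi\mapsto\pi\wedge\tau$.

Let $Q$ be $\Pi$ or $\Pi\setminus\{\hat1\}$. For $\pi'\le\tau$, the poset
\[
\{\pi\in Q:\pi\wedge\tau\ge\pi'\}=\{\pi\in Q:\pi\geq\pi'\}
\]
has a least element, so it is contractible. By cofinality, the pullback $\mathcal C(\Pi_{\le\tau})\to\mathcal C(Q)$ is a quasi-isomorphism for both choices of $Q$. Hence the restriction map defining $\cP(L)$ is a quasi-isomorphism at $z$.
\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem~\ref{thm:bps}]
The module $H(\cP(L))$ is finitely generated. By Proposition~\ref{prop:supp}, its quotient $\BPS(L)$ is supported at the origin, so it is finite-dimensional. It is a link invariant by Theorem~\ref{thm:split}(3). Changing the order on $I$ only rescales the $M_\pi$ by signs.

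By Proposition~\ref{prop:sl2}, $\slt$ acts on $\cP(L)$. Multiplication $\langle\bar x,\bar y\rangle\otimes H(\cP(L))\to H(\cP(L))$ is graded and commutes with $F$. So its image is a subrepresentation, and $\slt$ acts on $\BPS(L)$. This proves (1).

The derivations $\partial_x,\partial_y$ commute with $\varphi$. As in \eqref{eq:trans}, it follows that
\begin{equation}\label{eq:free}
H(\cP(L))\cong\BPS(L)\otimes\CC[\bar x,\bar y].
\end{equation}
Since $\hat1$ is initial, the cohomology of $\mathcal C(\Pi)$ is $M_{\hat1}=\HY(L)$, in degree $p=0$. Filter $\mathcal C(\Pi)$ by the number of blocks of $\pi_0$. The associated graded is a direct sum over $\pi$ of the complexes of cochains on chains starting at $\pi$.

The poset $\Pi_{\le\pi}$ is the product of the partition lattices of the blocks of $\pi$. By Theorem~\ref{thm:split}(1), the diagram on it is an external tensor product. So the Eilenberg--Zilber shuffle map gives a quasi-isomorphism from the summand indexed by $\pi$ to $\bigotimes_{J\in\pi}\cP(L_J)$. Together with \eqref{eq:free} this proves (2).

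For a cable, $S_\bn$ acts on $\cP(L^\bn)$ by Proposition~\ref{prop:equiv}, and it fixes $\bar x$ and $\bar y$. The action commutes with $\slt$ by Proposition~\ref{prop:sl2}, and it is an invariant by Proposition~\ref{prop:markov}. The shuffle map is symmetric, so the spectral sequence is equivariant. Its differentials preserve $(k,g,h)$ and raise $p$ by one, so they preserve characters. A sum over set partitions of tensor products over the blocks has as its generating function the plethystic exponential. Therefore
\[
Z_L=\Exp\Bigl(\frac{1}{(1-q)(1-t)}\sum_{\mu\neq\emptyset}\ch\Hom_{S_\bn}\bigl(V_\mu,\BPS(L^\bn)\bigr)\,s_\mu(X)\Bigr),
\]
which completes (3).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Theorem~\ref{thm:bps}, $N_\mu$ is the character of a finite-dimensional space with an $\slt$-action whose Weyl group exchanges $q$ and $t$. This space lies in even degrees $g$, so the exponents of $q$ and $t$ differ by integers.
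\end{proof}

\subsection{Examples}

For a knot, $\BPS(K)=\HY(K)/(x,y)$. For a split link, the maps $M_\pi\to M_{\pi\wedge\tau}$ in the proof of Proposition~\ref{prop:supp} are isomorphisms everywhere, so $\BPS$ vanishes. For a link with two components, $\BPS$ is the kernel of $\varphi$ in degree $p=0$ plus its cokernel in degree $p=1$, both taken modulo $(\bar x,\bar y)$.

The $2$-cable of the unknot with framing $1$ is the positive Hopf link. Here $\varphi$ is the injective splitting map of \cite{GH}. Its cokernel is free over $\CC[\bar x,\bar y]$ on the Hochschild classes $dx_1-dx_2$ and $dx_1\wedge dx_2$, both of which are antisymmetric. So $N_{(2)}=0$ and $N_{(1,1)}=a-a^2$. Theorem~\ref{thm:lmov} then gives
\[
\frac{a-1}{z}\bigl(q^{1/2}s_{(2)}-q^{-1/2}s_{(1,1)}\bigr)
\]
for the quadratic term of the logarithm. This agrees with a direct computation from the quantum dimensions.

\section{Relation with colored HOMFLY-PT invariants}

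\subsection{Invariants of Young subgroups}

By Proposition~\ref{prop:markov}, we may assume that all twisting numbers are zero. In this subsection we set $y=0$, we let $C$ be the complex of the cable, and we use the untwisted action.

Let $Y\subset S_\bn$ be a Young subgroup. Let $R'\subset R$ be the ring of polynomials that are invariant under the corresponding factor of $Y$ in each bundle separately. Let $\Ind$ and $\Res$ denote $R$ as an $(R,R')$-bimodule and as an $(R',R)$-bimodule.

We use the fork-sliding property of Rickard complexes \cite{WW,HRW}. It provides an invertible bounded complex $C'$ of $R'$-bimodules, projective on each side, such that
\begin{equation}\label{eq:fork}
C\otimes\Ind\simeq\Ind\otimes C',\qquad C'\otimes\Res\simeq\Res\otimes C .
\end{equation}
Up to a shift, $C'$ is the Rickard complex of the cable colored by the block sizes of $Y$. Fork sliding also shows that $B_s$ slides along any one bundle.

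\begin{proposition}\label{prop:young}
The space of $Y$-invariants in $H(\HH(R,C))$ is isomorphic to $H(\HH(R',C'))$.
\end{proposition}

\begin{proof}
The homology of $C$ is a shift of the twisted bimodule $R_w$. Let $B$ be a Bott--Samelson bimodule on one bundle. By invertibility of $C$, maps $C\otimes B\to B\otimes C$ correspond bijectively to the bimodule maps that they induce on homology. So there is a unique sliding equivalence inducing the tautological identification on homology. These equivalences are natural and multiplicative in $B$, so they extend to all Soergel bimodules.

Place a copy of $B$ on every bundle of $K_\kappa$, and let $T_B$ be the trace of the sliding equivalence. It is multiplicative in $B$ and insensitive to shifts of $g$. It is additive by Lemma~\ref{lem:cyc}. So $B\mapsto T_B$ factors through the split Grothendieck ring at $q=1$, which is $\ZZ[S_{n_\kappa}]$ with $[B_s]=1+s$.

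Apply Lemma~\ref{lem:cyc} to $X^+=[B_s\to R]$. It shows that $s$ acts as $T_{B_s}-1$. So $T$ is the untwisted action. In particular, the trace for $\Ind\otimes\Res$ is $\sum_{w\in Y}w$.

Normalize the equivalences \eqref{eq:fork} so that they too are tautological on homology. Their traces are maps in both directions between $H(\HH(R,C))$ and $H(\HH(R',C'))$. The composite on the first space is $\sum_{w\in Y}w$. The composite on the second space is the trace for $\Res\otimes\Ind=R'\otimes\bigotimes_cH_c$. Here $H_c$ is the span of a homogeneous basis of the polynomials of bundle $c$ over the invariants, and we take the same basis for all bundles of one component.

Since $C'$ is invertible, this last sliding equivalence is again determined by its effect on homology. So it cyclically permutes the factors $H_c$ of each component, and its trace is $|Y|$. The proposition follows.
\end{proof}

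\subsection{Euler characteristics}

\begin{proof}[Proof of Theorem~\ref{thm:lmov}]
Write $\chi$ for $\ch$ at $(qt)^{1/2}=1$, and put $|\bn|=\sum n_\kappa$. For a braid on $m$ strands, consider $(q/a)^{m/2}\chi H(\HH(C(\beta)))$ at $y=0$. By the formulas of \S\ref{sec:rouq}, it satisfies the skein, kink and circle relations fixed in the introduction. So it is the framed HOMFLY-PT invariant.

The class of $\Ind\otimes\Res$ in the Hecke algebra is the $q$-symmetrizer of $Y$ on every bundle, multiplied by the graded rank of $R$ over $R'$. By \eqref{eq:fork} and rotation,
\[
\HH(R,C\otimes\Ind\otimes\Res)\simeq\HH(R',C'\otimes\Res\otimes\Ind).
\]
The right side is a sum of shifts of $\HH(R',C')$, with multiplicity the same graded rank. Hence $\chi H(\HH(R',C'))$ is the Markov trace of the cable with the $q$-symmetrizer of $Y$ inserted.

Young's rule is the same for the symmetric group and for the Hecke algebra. So Proposition~\ref{prop:young}, applied to all $Y$, gives for the untwisted action
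\begin{equation}\label{eq:chi}
\chi\Hom_{S_\bn}\bigl(V_\lambda,\HHH(L^\bn)\bigr)=(a/q)^{|\bn|/2}\,W_\lambda(L).
\end{equation}
The prefactor includes the contribution of the lines $\mathcal L_i$.

The Koszul complex in the variables $y_i$ gives an equivariant spectral sequence from $\mathrm{Tor}^{\CC[y]}(\HY,\CC)$ to $\HHH$. Its terms are finitely generated over $\CC[x]$, and its differentials preserve $\chi$. So for $w\in S_\bn$ we have an identity of rational functions
\[
\chi(w\mid\HY)\,\det(1-q^{-1}w\mid\CC^I)=\chi(w\mid\HHH).
\]
On Frobenius characters, passing from $\HHH$ to $\HY$ is therefore the substitution $X\mapsto X/(1-q^{-1})$. Twisting by the sign character sends $s_\lambda[X]$ to $(-1)^{|\lambda|}s_\lambda[-X]$. Combining this with \eqref{eq:chi}, we obtain
\[
Z_L\big|_{qt=1}=\sum_\lambda(-1)^{\sum f_\kappa|\lambda^\kappa|}\,W_\lambda(L)\prod_\kappa s_{\lambda^\kappa}\Bigl[\frac{(-1)^{f_\kappa}a^{1/2}X_\kappa}{q^{1/2}-q^{-1/2}}\Bigr].
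\]

Both this substitution and the specialization commute with $\Log$, and $(1-q)(1-q^{-1})=-z^2$. So the formula follows from Theorem~\ref{thm:main}. Finally, $N_\mu(a,q,q^{-1})$ is a Laurent polynomial in $q$ that is invariant under $q\mapsto q^{-1}$. Hence it is a polynomial in $z^2$.
\end{proof}

\section{Further directions and conjectures}

\subsection{Positivity}

We have not proved that the coefficients of $N_\mu$ have predictable signs, since cancellation in the degree $p$ is possible. The Hopf link and the positivity conjecture of \cite{KN} suggest the following.

\begin{conjecture}
Let $U$ be the unknot with positive framing. Then $\BPS(U^n)$ is concentrated in degree $p=n-1$.
\end{conjecture}

\subsection{Hilbert schemes}

In the approach of \cite{OR}, link homology is the cohomology of a complex of sheaves on a Hilbert scheme of points in the plane. Proposition~\ref{prop:supp} suggests that $\BPS(L^\bn)$ has a similar description in terms of the punctual Hilbert scheme. We do not know such a description. It would give a way to compare $\BPS$ with the cohomology of the moduli spaces of branes considered in \cite{LMV,GSV}.

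\end{document}
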